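\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\eps{\epsilon}

\begin{document}

\title[Simplex decompositions]{Simplex decompositions of dense hypergraphs and completion of latin hypercubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a divisible $k$-uniform hypergraph, partite or not, decomposes into simplices once it has a well-spread fractional decomposition and each octahedron has many apexes. This gives the sharp form of Hall's theorem on latin rectangles in every higher dimension. An $n\times n\times m$ latin cuboid can be completed whenever $m\le(1/4-o(1))n$, and $1/4$ is best possible; in dimension $k$ the constant is $2^{1-k}$. We also find, to within a factor $8k$, the density up to which partial latin hypercubes can be completed.
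\end{abstract}

\maketitle

\section{Introduction}

\subsection{Decompositions}

A \emph{simplex decomposition} of a $k$-uniform hypergraph, or $k$-graph, is a partition of its edges into copies of $K_{k+1}^k$. For the complete $k$-graph on $n$ vertices this is a Steiner system $S(k,k+1,n)$. Let $\delta_k$ be the infimum of those $\delta$ for which the usual divisibility conditions guarantee a simplex decomposition in every large $k$-graph with minimum codegree at least $\delta n$.

For graphs, Barber, K\"uhn, Lo and Osthus \cite{BKLO} reduced the problem to its fractional relaxation, and Delcourt and Postle \cite{DP} recently proved Nash-Williams' conjecture, so that $\delta_2=3/4$. Far less is known for $k\ge3$. Keevash \cite{K1} showed that $\delta_k<1$, and the explicit bound of Glock, K\"uhn, Lo and Osthus \cite{GKLO} has the form $1-\delta_k\ge k^{-O(k)}$. Fractional thresholds are studied in \cite{BKLMO}.

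One can also ask for a design whose blocks come from a prescribed hypergraph. Lee \cite{Lee} reduced this problem for Steiner triple systems to a fractional one, and gave a parity obstruction at codegree $3n/4-O(1)$. Delcourt, Lesgourgues and Postle \cite{DLP} have now shown that codegree $(3/4+o(1))n$ suffices.

\subsection{Decompositions in the partite setting}

Bowditch and Dukes \cite{BD} showed that locally balanced $3$-partite graphs with at least $96\%$ of the full degree have fractional triangle decompositions. A theorem of Barber, K\"uhn, Lo, Osthus and Taylor \cite{BKLOT} turns these into exact decompositions. It is pointed out in \cite{BD} that this last step has no counterpart for hypergraphs. Keevash \cite{K2} has since decomposed typical partite hypergraphs, and more general extendable ones, but his hypotheses ask for common neighbours of a very large number of sets. Our aim is a fractional-to-exact theorem which asks for as few as possible.

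Fix $k\ge2$ and put $I=\{0,1,\dots,k\}$. A \emph{host} of order $n$ consists of sets $X_0,\dots,X_k$ with $2^{-k}n\le|X_i|\le n$, any two of which are equal or disjoint. The distinct ones are its \emph{classes}. The host is \emph{partite} if it has $k+1$ classes; a host with one class gives the ordinary setting.

A \emph{simplex} is a set of $k+1$ distinct vertices $x_i\in X_i$. When such a listing is fixed, $i$ is the \emph{position} of $x_i$. Subsets of simplices of sizes $k$ and $k-1$ are \emph{faces} and \emph{ridges}. A face \emph{omits} the class from which it needs a vertex to become a simplex. A \emph{hypergraph} $G$ is a set of faces, and $T(G)$ is the set of simplices with all faces in $G$.

We identify sets with their indicator vectors. Write $\partial T$ for the sum of the faces of a simplex $T$, and extend $\partial$ linearly. A \emph{fractional decomposition} of $G$ is a vector $f\ge0$ with $\partial f=G$, and a \emph{decomposition} is an integral one.

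Call $G$ \emph{divisible} if for each subset $e$ of a ridge there is an integer $\lambda_e$ with the following property. For every class $X$, the number of faces of $G$ containing $e$ and omitting $X$ is $\lambda_e$ times the corresponding number for a single simplex containing $e$. This is necessary for a decomposition, and is unaffected by adding or subtracting some $\partial T$. It is the usual divisibility condition when there is one class, and local balance when the host is partite.

An \emph{octahedron opposite} $j\in I$ consists of $k$ disjoint pairs $\{x_i,y_i\}\subseteq X_i$, $i\ne j$. Its ridges are the $k2^{k-1}$ sets formed by $k-1$ vertices from different pairs. A further vertex $z\in X_j$ is an \emph{apex} if $\rho+z\in G$ for each of these ridges $\rho$. We say that $G$ is $\alpha$-\emph{conic} if every octahedron has at least $\alpha n$ apexes.

\begin{thm}\label{main}
Let $k\ge2$, $\alpha>0$ and $n\ge n_0(k,\alpha)$. Let $G$ be a divisible $\alpha$-conic hypergraph in a host of order $n$. If $G$ has a fractional decomposition $f$ with $\alpha/n\le f(T)\le1/(\alpha n)$ for all $T\in T(G)$, then $G$ has a decomposition.
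\end{thm}

For $k=2$, being conic follows from any relative minimum degree above $3/4$. For larger $k$, a codegree version of the theorem gives the right exponential order for $1-\delta_k$.

\begin{thm}\label{delta}
We have $1-\delta_k\ge 1/(k2^{k+2})$ for all $k\ge2$, and $1-\delta_k\le(k+1)2^{1-k}$ for $k\ge7$.
\end{thm}

The proof of Theorem~\ref{main} uses Keevash's idea of a randomized algebraic template, and his scheme of removing negative cliques by exchanges \cite{K1,K4}. What is new is that every exchange is assembled from \emph{boxes}, that is, copies of $K^k_{2,\dots,2}$. The boxes are glued so that each new vertex has only to be the apex of one octahedron.

\subsection{Latin hypercubes}

Call a subset of $[n]^k$ a \emph{layer} if it meets every axis-parallel line exactly once. Layers are permutations for $k=2$ and latin squares for $k=3$. A $k$-dimensional \emph{latin hypercuboid} of order $n$ is a list of $m$ disjoint layers. Equivalently, it is an $n\times\dots\times n\times m$ array on $n$ symbols with no symbol repeated in a line. It is a \emph{latin hypercube} if $m=n$.

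Hall \cite{Hall} proved that every latin rectangle can be completed to a latin square. The analogue for cuboids is false \cite{Horak}. Kochol \cite{Kochol} found non-completable $n\times n\times m$ cuboids whenever $n/2<m\le n-2$, and Bryant, Cavenagh, Maenhaut, Pula and Wanless \cite{BCMPW} reached $m=n/2$. The least $m$ for which completion can fail is studied in all dimensions in \cite{BDKOW}. We determine it asymptotically.

\begin{thm}\label{cuboid}
Let $k\ge3$, $\eps>0$ and $n\ge n_0(k,\eps)$.
\begin{enumerate}
\item[(a)] A subset of $[n]^k$ meeting every line in exactly $d\ge(1-2^{1-k}+\eps)n$ points is a union of $d$ disjoint layers. Hence every latin hypercuboid with at most $(2^{1-k}-\eps)n$ layers can be completed.
\item[(b)] If $2^{k-1}$ divides $n$, some latin hypercuboid with at most $(2^{1-k}+\eps)n$ layers cannot be completed.
\end{enumerate}
\end{thm}

Part (a) has a counterpart for Steiner systems. For $k=3$, it says that a $3$-graph above the threshold of \cite{DLP} splits entirely into Steiner triple systems, provided that its codegrees are all equal.

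\begin{thm}\label{large}
Let $k\ge3$, $\eps>0$ and $n\ge n_0(k,\eps)$, where $k-j$ divides $\binom{n-j}{k-1-j}$ for $0\le j\le k-2$. A $k$-graph on $n$ vertices in which all codegrees equal $d\ge(1-2^{1-k}+\eps)n$ is a union of $d$ disjoint systems $S(k-1,k,n)$. Hence any collection of at most $(2^{1-k}-\eps)n$ disjoint such systems extends to a large set.
\end{thm}

A \emph{partial latin hypercube} is a set of face-disjoint simplices in the partite host with all classes of size $n$. We regard $X_0$ as the set of symbols and $X_1\times\dots\times X_k$ as the set of cells. It is $c$-\emph{dense} if every ridge lies in at most $cn$ of its simplices. Let $c_k$ be the supremum of those $c$ for which all $c$-dense partial latin hypercubes of large order can be completed.

Daykin and H\"aggkvist \cite{DH} conjectured that $1/4$-dense partial latin squares can be completed. The bound $c_2\ge0.04$ from \cite{BD,BKLOT} has recently been raised to $1/5$ in \cite{HC}; see also \cite{ABLP}. For $k\ge3$, the general theorem of \cite{K2} yields only a very small positive constant. Related avoidance results for cubes appear in \cite{CMP}.

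\begin{thm}\label{dense}
For $k\ge3$ we have $1/(k2^{k+2})\le c_k\le2^{1-k}$. If $k$ is a prime power, then also $c_k\le1/k^2$.
\end{thm}

\subsection{Organization of the paper}

Section~\ref{sec-box} introduces boxes and uses them to adjust fractional decompositions. Section~\ref{sec-pack} collects three facts about packings. The template is built in Section~\ref{sec-temp}, and Theorem~\ref{main} is proved in Section~\ref{sec-pf}, along with Theorems~\ref{cuboid}(a) and~\ref{large}. Section~\ref{sec-sys} solves the linear system needed for the lower bounds in Theorems~\ref{delta} and~\ref{dense}. The obstructions are in Section~\ref{sec-bar}, and some open problems in Section~\ref{sec-disc}.

\section{Boxes}\label{sec-box}

Throughout, $n$ is large in terms of all other parameters. A \emph{packing} is a set of face-disjoint simplices. A multiset or nonnegative weighting of faces, or of simplices, is $\theta$-\emph{bounded} if every ridge lies in members of total weight at most $\theta n$. In that case,
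\begin{equation}\label{bdd}
\text{any $j\le k-1$ vertices lie in members of total weight $O(\theta n^{k-j})$.}
\end{equation}
A simplex through a ridge has exactly two faces through it. So $\partial M$ is $2\theta$-bounded when $M$ is $\theta$-bounded. We write $\Phi\sim\Psi$ if $\partial\Phi=\partial\Psi$.

A \emph{box} on a listed simplex $(x_0,\dots,x_k)$ consists of $k+1$ disjoint pairs $\{x_i,y_i\}\subseteq X_i$. For $S\subseteq I$, its \emph{corner} $[S]$ is the simplex using $y_i$ for $i\in S$ and $x_i$ for $i\notin S$. Each face of the box lies in one corner with $|S|$ even and one with $|S|$ odd, so
\begin{equation}\label{box}
\sum_{S\subseteq I}(-1)^{|S|}[S]\sim0.
\end{equation}
For $k=2$ this is the eight-term identity used in \cite{BD} to compute the rank of the inclusion matrix.

\begin{lemma}\label{count}
Let $G$ be $\alpha$-conic. Suppose that the $x_i$ are given, and so are the $y_i$ for $i$ outside some $J\subseteq I$. There are at least $(\alpha n/2)^{|J|}$ ways to finish the box, avoiding any given $O(1)$ vertices, so that every face containing a newly chosen vertex lies in $G$.
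\end{lemma}

\begin{proof}
Choose the vertices one at a time. When we come to $y_j$, the vertices already fixed in the other positions lie in an octahedron opposite $j$. All but $O(1)$ of its apexes are suitable.
\end{proof}

The faces of the original simplex need not be in $G$. This lets us move weight away from deleted faces.

\begin{lemma}\label{stable}
Let $G$ be $\alpha$-conic, with a fractional decomposition $f$ as in Theorem~\ref{main}. Let $M\subseteq T(G)$ be a $\beta$-bounded packing, where $\beta$ is small in terms of $k$ and $\alpha$. Then $G'=G-\partial M$ has a fractional decomposition with all weights at most $2/(\alpha n)$.
\end{lemma}

\begin{proof}
Implied constants depend only on $k$ and $\alpha$. For small $\beta$, the hypergraph $G'$ is $\alpha/2$-conic. Let $f'$ be the restriction of $f$ to $T(G')$, and put $g=f-f'-M$. Then $\partial g=G'-\partial f'$ vanishes outside $G'$. It suffices to find $g'\sim g$ supported on $T(G')$ with entries $O(\beta/n)$, for then $f'+g'$ is as required.

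The weighting $|g|$ puts total weight at most $2$ on a face of $\partial M$. It puts weight $O(\beta)$ on a face of $G'$, since at most $2k\beta n$ simplices through that face have a face in $\partial M$. It puts none on other faces. Hence $|g|$ is $O(\beta)$-bounded.

List each $\sigma$ in the support of $g$, and choose uniformly a box on $\sigma$ in which all faces containing some $y_i$ are in $G'$. Using (\ref{box}), replace $\sigma$ by the expectation of $\sum_{S\ne\emptyset}(-1)^{|S|+1}[S]$. By Lemma~\ref{count}, any $s$ of the $y_i$ take prescribed values with probability $O(n^{-s})$.

Corners with $|S|=s\ge2$ are in $T(G')$. By (\ref{bdd}), they give any fixed simplex a total absolute weight of $O(\beta n^{s-1})\cdot O(n^{-s})=O(\beta/n)$. The other corners have the form $e+y$, with $e$ a face of $\sigma$, and all their faces other than $e$ are in $G'$. Those with $e\in G'$ are in $T(G')$ and receive weight $O(\beta/n)$. For $e\in\partial M$ we are left with $\sum_y u(e,y)(e+y)$, where
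\[
|u(e,y)|=O(1/n)\quad\text{and}\quad\sum_yu(e,y)=\partial g(e)=0.
\]

Write this sum as a nonnegative combination of differences $(e+y)-(e+y')$, in which each $y$ appears with total weight $|u(e,y)|$. For each difference, choose uniformly a box on $e+y$ that pairs $y$ with $y'$, such that all faces containing one of its $k$ new vertices are in $G'$. By (\ref{box}), we may replace the difference by the expected signed sum of the corners that contain a new vertex.

These corners are in $T(G')$. Indeed, a face of such a corner with no new vertex is a face of $e+y$ or $e+y'$ other than $e$. A corner with $s\ge1$ new vertices consists of these, $k-s$ vertices of $e$, and one of $y,y'$. So a fixed simplex receives total absolute weight $O(\beta n^s)\cdot O(1/n)\cdot O(n^{-s})=O(\beta/n)$.
\end{proof}

\section{Packings}\label{sec-pack}

We begin with a consequence of the nibble. For a weighting $w$ of simplices, let $w(\rho)$ be the total weight of those containing the ridge $\rho$.

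\begin{lemma}\label{nibble}
Suppose $0\le w\le C/n$ and $\partial w\le1$, where $C$ is fixed. There is a packing in the support of $w$ in which every ridge $\rho$ lies in at least $w(\rho)-o(n)$ simplices.
\end{lemma}

\begin{proof}
We use \cite[Theorem 1.2]{EGJ} with $\delta=1/2$. It concerns a $(k+1)$-graph with degrees at most $\Delta$ and codegrees at most $\Delta^{1/2}$, for $\Delta$ large, and a family of edge sets. Suppose that the numbers of edges and of sets are polynomial in $\Delta$, and that each set has size at least $\Delta^{3/2}$. Then some matching meets each of the sets $E$ in $(1+o(1))|E|/\Delta$ edges.

Keep each simplex $T$ independently with probability $\sqrt n\,w(T)$. By Chernoff's bound, with high probability each face is in at most $\Delta=(1+n^{-1/5})\sqrt n$ kept simplices, and each ridge with $w(\rho)\ge\sqrt n$ is in $(1+o(1))\sqrt n\,w(\rho)$ of them. Two faces lie in at most one common simplex. Apply the quoted result with faces as vertices, kept simplices as edges, and one set for each such ridge.
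\end{proof}

Next we need Keevash's theorem for typical hypergraphs. Assign a density $\gamma_X$ to each class $X$, and put $\gamma(e)=\gamma_X$ when $e$ omits $X$. Call $J$ $(\xi,h)$-\emph{typical} if
\[
|\{x\in X:\rho_1+x,\dots,\rho_s+x\in J\}|=(1\pm\xi)|X|\prod_{i=1}^s\gamma(\rho_i+x)
\]
for each class $X$ and all $s\le h$ distinct ridges $\rho_i$ that form faces with vertices $x\in X$. The product does not depend on $x$.

\begin{thm}[Keevash]\label{typical}
Given $k$ and $\gamma_0>0$, there are $\xi>0$ and $h\ge k$ such that, for large $n$, every divisible $(\xi,h)$-typical hypergraph with all $\gamma_X\ge\gamma_0$ has a decomposition.
\end{thm}

For one class and for partite hosts, this is contained in Theorems~1.5 and~1.7 of \cite{K2}. Other hosts are needed only for Theorem~\ref{large}, and are covered by the theorem on generalised partite decompositions in \cite{K3}.

We cannot apply Theorem~\ref{typical} inside $G$. We use it in the complete host instead, to get a sparse signed decomposition.

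\begin{lemma}\label{signed}
For each $\gamma\in(0,1)$ there is $\theta>0$ such that every divisible $\theta$-bounded hypergraph $L$ equals $\partial M^+-\partial M^-$ for some $\gamma$-bounded packings $M^+,M^-$ in the host.
\end{lemma}

\begin{proof}
Here implied constants depend on $k$ and $\gamma$. Put $\gamma_X=\gamma|X|/(2n)$, and take $\xi,h$ from Theorem~\ref{typical}. Form $R$ by selecting each face $e$ of the host independently with probability $\gamma(e)$. With high probability $R$ is $(o(1),h)$-typical. Each face of $R$ then lies in $(1+o(1))D$ members of $T(R)$, where
\[
D=(\gamma/2)^k\,n\prod_{i\in I}(|X_i|/n).
\]
At most $k\theta n$ of these contain another face in $L$.

Thus a suitable constant weighting $w=(1-o(1))/D$ of $T(R\setminus L)$ has $1-O(\theta)\le\partial w\le1$ on $R\setminus L$. Lemma~\ref{nibble} gives a packing $M^-\subseteq T(R\setminus L)$ for which $R-\partial M^-$ is $O(\theta)$-bounded.

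Now $J=L+\partial M^-$ is a divisible hypergraph that differs from $R$ by an $O(\theta)$-bounded set. It is therefore $(\xi,h)$-typical for small $\theta$, and we let $M^+$ be a decomposition of it. Both packings are $\gamma$-bounded because $J$ is $2\gamma$-bounded.
\end{proof}

Our last tool makes many random choices disjoint.

\begin{lemma}\label{lll}
Let $A_1,\dots,A_q$ be independent random sets, each of size at most $b$. If each element lies in at most $1/(8b)$ of them in expectation, then they are pairwise disjoint with positive probability.
\end{lemma}

\begin{proof}
For fixed $i$, the events $A_i\cap A_j\ne\emptyset$, $j\ne i$, have total probability at most $1/8$. Each such event is mutually independent of all those involving neither $i$ nor $j$. The rest have total probability at most $1/4$, so the asymmetric local lemma \cite{MR} applies.
\end{proof}

\section{An algebraic template}\label{sec-temp}

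In this section $G$ is $\alpha$-conic and $\beta\in(0,1)$ is fixed. Implied constants depend on $k$, $\alpha$ and $\beta$.

\subsection{Two gadgets}

A gadget is an abstract union of boxes, whose vertices are divided into \emph{roots} and \emph{free vertices}. Subscripts indicate positions.

\emph{Gadget 1} is a single box, with roots $x_i$ and free vertices $y_i$. With $\sigma=[\emptyset]$, we have
\begin{equation}\label{g1}
\sigma\sim\sum_{S\ne\emptyset}(-1)^{|S|+1}[S].
\end{equation}

\emph{Gadget 2} has roots $x_i,u_i$ and free vertices $y_i,z^i_j$, where $i,j\in I$ and $j\ne i$. Put $\tau=\{x_0,\dots,x_k\}$ and $\sigma_i=\tau-x_i+u_i$. The gadget consists of the box $B$ with pairs $\{x_j,y_j\}$ and, for each $i$, the box $B_i$ with pairs $\{u_i,y_i\}$ and $\{x_j,z^i_j\}$, $j\ne i$.

For $S\subseteq I\setminus\{i\}$ and $v\in\{u_i,y_i\}$, let $[S,v]_i$ be the corner of $B_i$ that uses $v$ and uses $z^i_j$ exactly when $j\in S$. Then $[\emptyset,u_i]_i=\sigma_i$, while $[\emptyset,y_i]_i$ is the corner $[\{i\}]$ of $B$. Applying (\ref{box}) to every box gives
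\begin{equation}\label{g2}
\sum_{i}\sigma_i-\tau\sim\sum_{|S|\ge2}(-1)^{|S|}[S]+\sum_i\sum_{S\ne\emptyset}(-1)^{|S|}\bigl([S,y_i]_i-[S,u_i]_i\bigr).
\end{equation}
A corner is \emph{negative} if it has coefficient $-1$ on the right of (\ref{g1}) or (\ref{g2}).

\begin{prop}\label{gadget}
In each gadget:
\begin{enumerate}
\item[(a)] every negative corner has at least two free vertices;
\item[(b)] two faces of negative corners with the same free vertices lie in a common box, and are equal if they omit the same position;
\item[(c)] no face belongs to two negative corners.
\end{enumerate}
\end{prop}

\begin{proof}
In Gadget 1, the negative corners are the $[S]$ with $|S|\ge2$ even. In Gadget 2, they are the $[S]$ with $|S|\ge3$ odd, the $[S,y_i]_i$ with $|S|$ odd, and the $[S,u_i]_i$ with $|S|\ge2$ even. This gives (a).

Every pair of every box has one root and one free vertex. So a face of a given box is determined by its free vertices and the position it omits. Also, the negative corners of one box all have the same parity in it. This settles Gadget 1.

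In Gadget 2, a face of a negative corner of $B_i$ either contains some $z^i_j$, or is a face of $B$ whose only free vertex is $y_i$. A face of a negative corner of $B$ has at least two free vertices and no $z^i_j$. Parts (b) and (c) follow.
\end{proof}

To each negative corner $\kappa=(v_0,\dots,v_k)$ we attach new \emph{starred} vertices $v_0^*,\dots,v_k^*$, used for this corner only. The box on $\kappa$ with pairs $\{v_i,v_i^*\}$ is its \emph{switch}. The corners of a switch with an odd number of starred vertices are \emph{switch simplices}. By (\ref{box}), adding the switch simplices to $-\kappa$ gives a vector equivalent under $\sim$ to the sum of the remaining even corners. So all negative terms can be removed from (\ref{g1}) and (\ref{g2}) at the cost of the switch simplices.

A \emph{rooting} assigns host vertices to the roots, respecting positions, so that $\sigma$, or each of $\tau,\sigma_0,\dots,\sigma_k$, becomes a simplex. These need not be in $T(G)$. An \emph{embedding} extends a rooting by assigning distinct new vertices to the free and starred vertices, respecting positions, so that all faces of all switches lie in $G$. By Proposition~\ref{gadget}, the switch simplices of an embedding are pairwise face-disjoint.

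Let $r$ and $s$ be the numbers of free and starred vertices. Apply Lemma~\ref{count} to the box on the $x_i$, then to each $B_i$ in the case of Gadget 2, and then to each switch. This shows that
\begin{equation}\label{emb}
\text{every rooting has $\Omega(n^{r+s})$ embeddings.}
\end{equation}

\subsection{The template}

Let $\Lambda$ be a vector space over $\F_2$ of size $N$, where $n\le N<2n$. Choose independent uniformly random injections $\pi_i:X_i\to\Lambda$ for $i\in I$. The \emph{value} of a vertex $v$ in position $i$ is $\pi_i(v)$.

A \emph{placement} of a face assigns distinct positions to its vertices, compatibly with their classes. Independently, with probability $\beta/2$, give each face of $G$ a \emph{mark}. This is a uniformly random pair consisting of a number $t\in\{1,2\}$ and a placement.

Let $M_t$ consist of the listed simplices $(x_0,\dots,x_k)\in T(G)$ such that $\sum_i\pi_i(x_i)=0$ and each face is marked with $t$ and with the placement inherited from the listing. A marked face determines the position and the value of the remaining vertex. Hence the \emph{template} $M=M_1\cup M_2$ is a packing, and $M_1\cap M_2=\emptyset$.

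A \emph{realization} of Gadget $t$ is an embedding in which all switch simplices, listed by position, are in $M_t$.

\begin{lemma}\label{template}
With high probability, $M$ is $\beta$-bounded and every rooting of either gadget has $\Omega(n^r)$ realizations.
\end{lemma}

\begin{proof}
A ridge lies in at most $2n$ faces, so with high probability every ridge lies in at most $2\beta n$ marked faces. This gives the first claim.

Fix a rooting and condition on the values of its roots. Call an embedding a \emph{candidate} if
\begin{equation}\label{star}
\pi_i(v_i^*)=\sum_{j\ne i}\pi_j(v_j)\qquad(i\in I)
\end{equation}
for every negative corner $(v_0,\dots,v_k)$. Writing $a=\sum_j\pi_j(v_j)$, this says that $\pi_i(v_i^*)=\pi_i(v_i)+a$. In a candidate, the values on a switch simplex with $\ell$ starred vertices thus sum to $(1+\ell)a=0$. So the realizations are exactly the candidates whose faces have the right marks.

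Under (\ref{star}), the value of each free or starred vertex is an affine function of the vector in $\Lambda^r$ that lists the values of the free vertices. These functions are nonconstant by Proposition~\ref{gadget}(a). For vertices in the same position $i$, their linear parts are distinct. For two starred vertices this follows from Proposition~\ref{gadget}(b) and (c). For a starred and a free vertex, note that (\ref{star}) involves no free vertex of position $i$.

It follows that all but $O(N^{r-1})$ vectors in $\Lambda^r$ give values that, within each position, are distinct and avoid the values of the roots. Hence a fixed embedding is a candidate with probability $(1+o(1))N^{-s}$. By (\ref{emb}), the expected number of candidates is $\Omega(n^r)$.

For any choice of the $\pi_i$, there are at most $n^r$ candidates. Only $O(n^{r-1})$ of them use a given host vertex as a free or starred vertex, since this prescribes a nonconstant affine function. Regard each $\pi_i$, away from the roots in position $i$, as part of a random permutation. A transposition changes the number of candidates by $O(n^{r-1})$. By the bounded differences inequality for permutations \cite{McD}, there are $\Omega(n^r)$ candidates with probability $1-e^{-\Omega(n)}$.

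Fix such injections. The switch simplices of a candidate are face-disjoint, so its marks are all right with probability $\Omega(1)$. Let $b_e$ count the candidates having $e$ as a face of a switch. Such a face contains a free or starred vertex, so $b_e=O(n^{r-1})$. Also $\sum_eb_e=O(n^r)$, and therefore $\sum_eb_e^2=O(n^{2r-1})$. The bounded differences inequality now gives $\Omega(n^r)$ realizations with probability $1-e^{-\Omega(n)}$. Finally, take a union bound over the $O(n^{2k+2})$ rootings.
\end{proof}

Fix a template with these properties. A realization is determined by its free vertices. So, in a uniformly random realization of a given rooting,
\begin{equation}\label{prob}
\text{any $\ell$ free vertices have prescribed images with probability $O(n^{-\ell})$.}
\end{equation}

\begin{lemma}\label{spread}
Take a list of rootings of Gadget $t$ whose simplices $\sigma$, or $\tau,\sigma_0,\dots,\sigma_k$, together form a $\gamma$-bounded multiset. Choose a uniformly random realization of each. Then any $T\in M_t$ is a switch simplex in $O(\gamma)$ of them, in expectation.
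\end{lemma}

\begin{proof}
There are $O(1)$ roles for $T$. Fix one, belonging to the switch of a negative corner $\kappa$. The listed simplex $T$ and the sum $a$ of the values on $\kappa$ determine all the values on $\kappa$. So there are at most $N$ possible images of $\kappa$.

Suppose $\kappa$ has $\ell\ge2$ free vertices. Its $k+1-\ell$ roots all lie in one of the simplices of the rooting. By (\ref{bdd}), a given image is compatible with $O(\gamma n^{\ell-1})$ rootings, and by (\ref{prob}) each produces it with probability $O(n^{-\ell})$. The total is $N\cdot O(\gamma/n)=O(\gamma)$.
\end{proof}

\section{Proof of the main result}\label{sec-pf}

The template can absorb any sufficiently sparse remainder.

\begin{prop}\label{absorb}
For $\alpha,\beta\in(0,1)$ there is $\theta>0$ with the following property. Every $\alpha$-conic $G$ has a $\beta$-bounded packing $M\subseteq T(G)$ such that $L+\partial M$ has a decomposition whenever $L\subseteq G-\partial M$ is divisible and $\theta$-bounded.
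\end{prop}

\begin{proof}
Let $M$ be the template. Choose $\gamma$ small in terms of $k,\alpha,\beta$, and take $\theta$ from Lemma~\ref{signed}. Implied constants below do not depend on $\gamma$. Write $L=\partial M^+-\partial M^-$ as in that lemma.

\emph{First stage.} List each $\sigma\in M^+$, and independently choose a uniformly random realization of Gadget 1 rooted at it. For each face $e$ of $\sigma$, the right side of (\ref{g1}) has a positive term $e+y_e$, which we call the \emph{near corner} at $e$. Give each ridge of $e+y_e$ that contains $y_e$ a uniformly random label from a set of size $\lceil\sqrt\gamma\,n\rceil$. Let $A_\sigma$ consist of the switch simplices and the labelled ridges obtained from $\sigma$.

By Lemma~\ref{spread}, each member of $M_1$ lies in $O(\gamma)$ of the sets $A_\sigma$ in expectation. A given ridge $\rho$ receives a label only if $y_e=v$ and $e\supseteq\rho-v$ for some $v\in\rho$. By (\ref{bdd}) and (\ref{prob}), this happens $O(\gamma n^2)\cdot O(1/n)$ times in expectation. So each labelled ridge lies in $O(\sqrt\gamma)$ of the $A_\sigma$ in expectation.

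By Lemma~\ref{lll}, we can make the $A_\sigma$ pairwise disjoint. Then no member of $M_1$ is used twice. The near corners form an $O(\sqrt\gamma)$-bounded multiset, since the labels control their ridges through $y_e$ and the boundedness of $M^+$ controls the others. Let $U_1\subseteq M_1$ be the set of switch simplices used. Summing (\ref{g1}) and the switch identities gives
\begin{equation}\label{stage1}
M^++U_1\sim P_1+\sum_{e\in\partial M^+}(e+y_e),
\end{equation}
where $P_1$ is a nonnegative integer vector.

\emph{Second stage.} List each $\tau\in M^-$. Its face $e_i=\tau-x_i$ lies in $\partial M^+=L+\partial M^-$, so we may root Gadget 2 at $\tau$ with $\sigma_i=e_i+y_{e_i}$. As $M^-$ is a packing, each near corner is used at most once. The simplices of these rootings thus form an $O(\sqrt\gamma)$-bounded multiset.

By Lemmas~\ref{spread} and~\ref{lll}, there are realizations in which no member of $M_2$ is used twice. Let $U_2\subseteq M_2$ be the set used. Summing (\ref{g2}) and the switch identities gives
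\begin{equation}\label{stage2}
\sum_{e\in\partial M^-}(e+y_e)-M^-+U_2\sim P_2,
\end{equation}
where $P_2$ is a nonnegative integer vector.

Adding (\ref{stage1}), (\ref{stage2}) and the unused part of the template, we obtain
\[
L+\partial M=\partial\Bigl(P_1+P_2+\sum_{e\in L}(e+y_e)+(M-U_1-U_2)\Bigr).
\]
The vector in parentheses is nonnegative and integral, so it is a decomposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\beta$ small enough for Lemma~\ref{stable}, and take $\theta$ and $M$ from Proposition~\ref{absorb}. Lemma~\ref{stable} gives a fractional decomposition of $G'=G-\partial M$ with weights $O(1/n)$. By Lemma~\ref{nibble}, there is a packing $M'\subseteq T(G')$ for which $L=G'-\partial M'$ is $\theta$-bounded. Since $G$ is divisible, so is $L$. A decomposition of $L+\partial M$, together with $M'$, decomposes $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cuboid}(a)]
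Let $F\subseteq[n]^k$ be the given set. Use the partite host in which $X_1,\dots,X_k$ are copies of $[n]$ and $|X_0|=d$. Let $G_F$ consist of $F$ and all faces that meet $X_0$. In a decomposition of $G_F$, the points of $F$ joined to a fixed vertex of $X_0$ form a layer. So a decomposition gives the required partition.

Every face of $G_F$ lies in exactly $d$ members of $T(G_F)$. Hence the constant weighting $1/d$ is a fractional decomposition, and in particular $G_F$ is locally balanced.

Every vertex of $X_0$ is an apex of every octahedron opposite $0$. In an octahedron opposite $j\ge1$, only the $2^{k-1}$ ridges that avoid $X_0$ restrict the apex, and each excludes $n-d$ vertices. This leaves at least $n-2^{k-1}(n-d)\ge\eps n$ apexes. Theorem~\ref{main} applies. For the last assertion, let $F$ be the complement of the given layers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
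Let $F$ be the given $k$-graph, on a vertex set $V$. Take $X_1=\dots=X_k=V$ and a disjoint set $X_0$ of size $d$, and define $G_F$ as above. The weighting is the same, and the count of apexes changes only by $O(1)$.

It remains to check divisibility. If $e$ consists of a vertex of $X_0$ and $j\le k-2$ vertices of $V$, take $\lambda_e=\binom{n-j}{k-1-j}/(k-j)$. If $e$ consists of $j\le k-1$ vertices of $V$ only, take $\lambda_e=d\binom{n-j}{k-1-j}/(k-j)$. These are integers by hypothesis. In a decomposition of $G_F$, the edges of $F$ joined to a fixed vertex of $X_0$ form an $S(k-1,k,n)$.
\end{proof}

\section{The linear system}\label{sec-sys}

Here the host either is partite with all classes of size $n$, or has one class of size $n$. Each face lies in $n'$ simplices, where $n'=n$ or $n'=n-k$, respectively. As in \cite{BD}, we perturb the constant solution and estimate the error in the $\infty$-norm.

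In the partite case, call a real vector $b$ on the faces \emph{balanced} if at each ridge its sums in the two directions agree. With one class, every vector counts as balanced. Divisible hypergraphs and all vectors $\partial g$ are balanced. Put $K=2^{k+1}-1$.

\begin{lemma}\label{inverse}
Every balanced $b$ equals $\partial g$ for some $g$ with $\|g\|_\infty\le K\|b\|_\infty/n'$.
\end{lemma}

\begin{proof}
In the partite case, regard the part of $b$ omitting $X_i$ as a function $b_i$ on $X_0\times\dots\times X_k$ that does not depend on coordinate $i$. Let $E_i$ average over coordinate $i$, so that balance reads $E_lb_i=E_ib_l$. Put
\[
g=\frac1n\sum_{i\in I}\prod_{j<i}(1-E_j)\,b_i.
\]
The norm bound holds because $\sum_i2^i=K$. Terms with $i>l$ are killed by $E_l$, and the rest telescope:
\[
nE_lg=\sum_{i<l}\prod_{j<i}(1-E_j)E_ib_l+\prod_{j<l}(1-E_j)b_l=b_l.
\]

With one class, we use the classical local solution; see \cite{Wilson}. Given a face $e$ and a disjoint $(k+1)$-set $Z$, assign the weight $\phi_j=(-1)^j/\bigl((k+1)\binom kj\bigr)$ to each simplex in $e\cup Z$ that misses $j$ vertices of $e$. Then $e$ receives $(k+1)\phi_0=1$. A face in $e\cup Z$ that misses $j\ge1$ vertices of $e$ receives $j\phi_{j-1}+(k+1-j)\phi_j=0$.

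Average over $Z$, multiply by $b(e)$, and sum over $e$ to get $g$. After the averaging, a simplex missing $j$ vertices of $e$ has absolute weight $1/\bigl(n'\binom{n-k-1}{j}\bigr)$. A given simplex arises in this way from $\binom{k+1}{j+1}\binom{n-k-1}{j}$ faces $e$. Summing over $0\le j\le k$ gives the bound.
\end{proof}

\begin{prop}\label{codeg}
Let $c=1/(k2^{k+2})$, and let $G$ be divisible. Suppose that for each ridge $\rho$ and each class, at most $cn$ of the faces $\rho+x$ with $x$ in that class are missing from $G$. Then $G$ has a decomposition.
\end{prop}

\begin{proof}
An octahedron has at least $n-k2^{k-1}cn-O(1)$ apexes, so $G$ is $1/2$-conic. Let $\chi$ be the indicator of $T(G)$. A face of $G$ lies in at most $kcn$ simplices outside $T(G)$. Put $\eta=Kkcn/n'$, which is bounded below $1/2$ by a constant depending on $k$.

Let $b_0=G-\partial\chi/n'$, so that $\|b_0\|_\infty\le\eta/K$. Given a balanced $b_t$ supported on $G$, take $g_t$ from Lemma~\ref{inverse} and set $b_{t+1}=b_t-\partial(\chi g_t)$. This is again balanced and supported on $G$, where it equals $\partial((1-\chi)g_t)$. Hence $\|b_{t+1}\|_\infty\le\eta\|b_t\|_\infty$.

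It follows that $f=\chi\cdot(1/n'+\sum_{t\ge0}g_t)$ satisfies $\partial f=G$. On $T(G)$ we have $|n'f-1|\le\eta/(1-\eta)$, which is bounded away from $1$. Theorem~\ref{main} applies.
\end{proof}

With one class, this is the lower bound in Theorem~\ref{delta}. If $P$ is a $c$-dense partial latin hypercube, then the faces outside $\partial P$ form a hypergraph satisfying Proposition~\ref{codeg}, and a decomposition of it completes $P$. This is the lower bound in Theorem~\ref{dense}.

\section{Barriers}\label{sec-bar}

\subsection{A parity barrier}

Give each vertex $v$ a label $\varphi(v)\in\F_2^{k-1}$, and let $W$ be the family of $k$-sets whose labels sum to zero. The following observation extends the kind of parity argument used by Lee \cite{Lee} for triple systems. A polynomial of the same kind appears in work on coboundary expansion \cite{Wild}.

\begin{lemma}\label{parity}
Let $\mathcal B,\mathcal B'$ be families of $k$-sets such that each set of size less than $k$ lies in equally many members of both. Then $|\mathcal B\cap W|\equiv|\mathcal B'\cap W|\pmod2$.
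\end{lemma}

\begin{proof}
Over $\F_2$, the indicator of $e\in W$ is $\prod_{l=1}^{k-1}\bigl(1+\sum_{v\in e}\varphi(v)_l\bigr)$. Each term of the expansion involves at most $k-1$ vertices. So the indicator has the form $\sum_{\rho\subsetneq e}a(\rho)$, where $a$ does not depend on $e$. Sum this over each family.
\end{proof}

The lemma applies to any two layers, and to any two systems $S(k-1,k,n)$ on the same points.

\begin{proof}[Proof of Theorem~\ref{cuboid}(b)]
We may assume $\eps<1$. Identify each coordinate set with $\Gamma=\F_2^{k-1}\times\Z_s$, and let $\varphi$ be the first projection. For $t\in\Gamma$, the points of $\Gamma^k$ with sum $t$ form a layer $C_t$, and $W$ is the union of those with $t\in\ker\varphi$. Since $|C_0|=n^{k-1}$ is even, every layer meets $W$ in an even number of points.

We first construct a function $Y:\Gamma^k\to\{0,\pm1\}$ with all line sums zero, whose restriction to $W$ is $-p-p'$ for two points $p,p'$ on a common line. Let $u,w_3,\dots,w_k$ be a basis of $\F_2^{k-1}$. Take distinct elements $a_1',a_1,\dots,a_k$ with label $0$ and $b_1,b_2,b_3$ with label $u$. Consider the following points of $W$, each continuing with $a_4,\dots,a_k$:
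\[
p=(a_1,a_2,a_3),\quad p_1=(b_1,b_2,a_3),\quad p_2=(b_1,a_2,b_3),\quad p'=(a_1',a_2,a_3).
\]
Consecutive points differ in two coordinates, and in both the labels differ by $u$. Enlarge each consecutive pair to a $2\times\dots\times2$ subarray by using new elements in the other $k-2$ coordinates, with label differences $w_3,\dots,w_k$. Each subarray meets $W$ only in its two named points.

Let $Y_1,Y_2,Y_3$ be the alternating $\pm1$ functions on these subarrays that equal $+1$ at the named points, and put $Y=-Y_1+Y_2-Y_3$. Outside $W$, the only point in more than one subarray is $(b_1,a_2,a_3,\dots,a_k)$, where $Y=1$. So $Y$ is as claimed. Give the $O(1)$ elements involved distinct powers of $2$ as their $\Z_s$-coordinates. For large $s$, the points in the support of $Y$ then have distinct sums.

Form $A\subseteq\Gamma$ as follows. Include $\ker\varphi$ and the sums of the points where $Y=-1$. Exclude the sums of the points where $Y=1$. Include each other element independently with probability $\eps$. Then $F=\sum_{t\in A}C_t+Y$ is a subset of $\Gamma^k$ that meets every line in $m=|A|$ points and contains all of $W$ except $p$ and $p'$.

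With high probability $2^{1-k}n\le m\le(2^{1-k}+\eps)n$. By the bounded differences inequality and a union bound, with high probability any $2^{k-1}$ translates of $A$ have $\Omega(n)$ common elements. So the hypergraph $G_F$ from Section~\ref{sec-pf} is $\Omega(1)$-conic. It has the constant fractional decomposition $1/m$, and Theorem~\ref{main} partitions $F$ into $m$ layers.

In a completion of this hypercuboid, the layer through $p$ would avoid $p'$. It would then meet $W$ in exactly one point, which is impossible.
\end{proof}

\begin{proof}[Proof that $c_k\le2^{1-k}$ for $k\ge3$]
Take a latin hypercube of order $n$, and label $X_1,\dots,X_k$ uniformly at random. Let $P$ consist of the entries whose cells are in $W$. The entries through a ridge are disjoint outside it, so by Chernoff's bound $P$ is nonempty and $(2^{1-k}+o(1))$-dense with high probability.

Pick a cell of $W$, containing the symbol $z$, say. Since $k2^{1-k}<1$, some symbol does not occur in $P$ on any of the $k$ lines through this cell. Put that symbol in place of $z$. In any completion of the result, the layer of cells containing $z$ meets $W$ in one point fewer than it did originally. This contradicts Lemma~\ref{parity}.
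\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{delta}]
Take an $S(k,k+1,n)$, which exists for infinitely many $n$ by \cite{K1}, and label its points uniformly at random. Let $P$ consist of the blocks with a face in $W$. The blocks through a ridge are disjoint outside it. Given the labels on the ridge, each is in $P$ independently with probability at most $(k+1)2^{1-k}$. So, with high probability, $\partial P$ is $((k+1)2^{1-k}+o(1))$-bounded and $P$ has a block $e+z$ with $e\in W$.

For $k\ge7$ we have $k(k+1)2^{1-k}<1$. Hence there is $z'\ne z$ such that $e$ is the only face of $e+z'$ in $\partial P$. Replace $e+z$ by $e+z'$ to obtain a packing $P'$. It still covers every member of $W$ that avoids $z$.

The complement of $\partial P'$ is divisible and has minimum codegree at least $(1-(k+1)2^{1-k}-o(1))n$. A decomposition of it would extend $P'$ to a Steiner system. The derived system at $z$ would have one block fewer in $W$ than the original derived system, contrary to Lemma~\ref{parity}.
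\end{proof}

\subsection{A geometric barrier}

For small $k$, a counting obstruction does better than parity. The following example finishes the proof of Theorem~\ref{dense}. Its case $k=2$ is the familiar barrier at density $1/4$; compare \cite{Wanless}.

\begin{ex}
Let $k$ be a prime power, and let $\mathcal H\subseteq\F_k^{k+1}$ be the Hamming code. It is perfect, has minimum distance $3$, and has exactly one word with any prescribed $k-1$ coordinates. Take $X_i=\F_k\times\Z_s$ for a large prime $s$, so that $n=ks$. Choose $D\subseteq\Z_s$ of size $d=\lfloor s/k\rfloor+1$.

Let $P$ consist of the simplices $((a_i,x_i))_{i\in I}$ with $a\in\mathcal H$, $\sum_ix_i=0$ and $\sum_i ix_i\in D$. This is a partial latin hypercube in which each ridge lies in exactly $d=n/k^2+O(1)$ simplices. Moreover, $|P|=dn^{k-1}>n^k/k^2$.

Call a face \emph{special} if its $\F_k$-coordinates agree with those of a codeword. There are $(k+1)n^k/k$ special faces. Every simplex has at least one because $\mathcal H$ is perfect, and each member of $P$ has $k+1$. A completion of $P$ would therefore give $n^k+k|P|\le(k+1)n^k/k$, which is false.
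\end{ex}

\section{Discussion}\label{sec-disc}

Theorem~\ref{cuboid} shows that the hypothesis on octahedra in Theorem~\ref{main} cannot simply be dropped. The complement of the hypercuboid in part (b) gives a divisible hypergraph with a constant fractional decomposition and no decomposition. Its codegrees are only slightly below those that force it to be conic.

We have not determined $c_k$ or $\delta_k$ exactly, and our bounds add nothing for $k=2$. The remaining factor of order $k$ in Theorem~\ref{dense} has a clear source. When faces are missing in all directions, each of the $k2^{k-1}$ ridges of an octahedron can exclude apexes, whereas the parity barrier exploits only $2^{k-1}$ of them. It would be interesting to know whether $c_k$ has order $2^{-k}$. For cubes we have $1/96\le c_3\le1/9$, and the Hamming code is a natural candidate for the extremal structure.

The constant in Theorem~\ref{large} matches Lee's obstruction when $k=3$. However, we have not shown that it is best possible for hypergraphs whose codegrees are all equal. Finally, our arguments give no practical value of $n_0$, and they leave open whether the term $\eps n$ in Theorem~\ref{cuboid}(a) can be replaced by a constant.

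\end{document}
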